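\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\CM}{\mathsf{C}}
\newcommand{\tCM}{\widetilde{\mathsf{C}}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bs}{\boldsymbol{\sigma}}

\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Jac}{Jac}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}

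\begin{document}
\title{Mirror symmetry for the Hilbert scheme of points of a toric surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a mirror theorem for the Hilbert scheme of $n$ points of
an arbitrary nonsingular projective toric surface. The mirror is the
phase space of the Ruijsenaars-Schneider system, and the potential is
the trace of the Laurent polynomial mirror to the surface. Its
periods solve the equivariant quantum differential equation and
define a point of Givental's cone. As a consequence, the genus 0
Gromov-Witten theory of the Hilbert schemes of all rational surfaces
is determined.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $\Hilb_n(S)$ be the Hilbert scheme of $n$ points of a nonsingular
surface $S$. For $S=\C^2$, Okounkov and Pandharipande computed the
equivariant quantum cohomology \cite{OP1} and solved the connection
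problem for the quantum differential equation \cite{OP2}. They
predicted that the equation would remain exactly solvable for other
surfaces.

Here we solve it for all $n$ and all nonsingular projective toric
surfaces. No positivity of $-K_S$ is assumed. Every rational surface
deforms to a toric one, so the result covers the blow-up of $\PP^2$
in any number of points.

Let $b_1,\dots,b_r\in\Z^2$ generate the rays of the fan of $S$. The
mirror of $S$ is the Laurent polynomial
$$
\sum_i Q_i\,\bx^{b_i}\,,\qquad \bx=(x,y)\in U=(\C^*)^2\,.
$$
To obtain the mirror of $\Hilb_n(S)$, we replace $x$ and $y$ by
invertible $n\times n$ matrices, taken up to conjugation, with
\begin{equation}\label{rk1}
\rk\,(XY+q\,YX)\le 1\,.
\end{equation}
The variable $q$ will count degree with respect to
$$
D=c_1(\cO_S^{[n]})\,.
$$
A primitive vector $b\in\Z^2$ lifts to a unique conjugacy class of
primitive elements of the free group on $X$ and $Y$. Let $P_b$ be its
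trace, and put
\begin{equation}\label{W}
W=\sum_i Q_i\,P_{b_i}\,.
\end{equation}
For $\PP^2$, for example, $W=Q_1\tr X+Q_2\tr Y+Q_3\tr\,(XY)^{-1}$.
The variety \eqref{rk1} carries a natural volume form $\Omega$.

\vspace{10pt}
\noindent{\bf Theorem.} The periods
\begin{equation}\label{per}
\int f\ e^{-W}\,(\det X)^{t_1}(\det Y)^{t_2}\ \Omega\,,
\end{equation}
expanded at $Q=0$, give a complete solution of the equivariant
quantum differential equation of $\Hilb_n(S)$. For $f=1$, they define
a point of Givental's cone.
\vspace{10pt}

The precise statement is Theorem \ref{T2}. The case of the plane,
Theorem \ref{T1}, identifies the equation of \cite{OP1} with the
Gauss-Manin connection of $\tr X+\tr Y$. The roots of unity at which
that equation is singular are thereby explained: they are values of
$q$ at which \eqref{rk1} degenerates.

\subsection{Cancellation of poles}

Torus invariant curves in $\Hilb_n(S)$ move in families, so the
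recursion used in the toric mirror theorem is not available. We use
instead a characterization of the solutions of the quantum
differential equation by equivariant $K$-theory, Lemma \ref{gamma}.
After multiplication by the Gamma class, their poles in $t_1,t_2$
must cancel against every $K$-theory class.

For the periods \eqref{per}, the cancellation is hard to see at
$q=0$. We check it at $q=-1$. There the mirror becomes $\Sym^nU$, and
its periods break into products of periods of $S$. The connection
formula of \cite{OP2} and the Procesi bundle carry the cancellation
back to $q=0$.

\subsection{Relation to earlier work}

For $n=1$, the result is the toric mirror theorem
\cite{G1,HV,Br,I2}. The quantum cohomology of $\Hilb_2(\PP^2)$ was
found by Graber \cite{Gr}. For general $n$, explicit results are known for
the $A_m$-resolutions \cite{MO} and for elliptic surfaces
\cite{ObP}. Nesterov \cite{N} relates the invariants of $\Hilb_n(S)$
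to Donaldson-Thomas theory by wall-crossing, and Silversmith
\cite{Si} proves a mirror theorem for the orbifolds $\Sym^n\PP^r$.

The variety \eqref{rk1} is the Ruijsenaars-Schneider phase space
\cite{FR,Ob}. Koroteev and Zeitlin \cite{KZ} describe the quantum
$K$-theory ring of $\Hilb_n(\C^2)$ in terms of it. The integrand of
Section \ref{s_euler} has the shape suggested by three-dimensional
mirror symmetry \cite{AO,Sm}, and our use of logarithmic forms
follows Schechtman and Varchenko \cite{SV}.

The Gamma class structure is due to Iritani and to Katzarkov,
Kontsevich, and Pantev, see \cite{I1,CIJ}. Its compatibility with the
McKay correspondence for $\Hilb_n(\C^2)$ is proven in \cite{PT}.
Lemma \ref{gamma} extends the shift operator argument of
\cite{OP2,I2} to fractional shifts. Related cancellations appear for
quasimaps in \cite{AO}, and for varieties with isolated invariant
curves in Section 5.3 of \cite{Mi}. The induction of Section
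\ref{s_mm} is modeled on the uniqueness arguments of \cite{G1,Br}.

\section{The mirror}

\subsection{Fundamental solutions}\label{s_fund}

Let $T=(\C^*)^2$, with equivariant parameters $t=(t_1,t_2)$. Let $V$
be $\Hilb_n(\C^2)$ or $\Hilb_n(S)$. We identify a localized
cohomology class with the vector of its restrictions to the fixed
points $\lambda\in V^T$. For $E\in K_T(V)$, we write $E|_\lambda$ for
the character of the fiber at $e^{2\pi it}$. Set
$$
\Gamma_\lambda=\prod_w\Gamma(w)\,,\qquad
\Lambda_\lambda=\prod_w\big(1-e^{-2\pi iw}\big)\,,
$$
where $w$ runs over the tangent weights at $\lambda$.

The fundamental solution at $\tau\in H^*_T(V)$ is given by
$$
\big(L(\tau)\gamma\big)_\lambda=\gamma|_\lambda+\sum_{d,k}\frac{\sq^d}{k!}
\Big\langle\gamma,\tau,\dots,\tau,\frac{[\lambda]}{z-\psi}\Big\rangle_{0,k+2,d}\,,
$$
where $\sq^d$ is the Novikov monomial. We write $L=L(0)$. The
following properties are standard, see \cite{G2,I2}.
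\begin{enumerate}
\item[(L1)] We have $z\,\partial_\phi L(\tau)\gamma=L(\tau)(\phi*_\tau\gamma)$.
The inverse of $L(\tau)$ is its adjoint at $-z$.
\item[(L2)] The coefficients of $L$ are homogeneous rational functions
of $t,z$. Their denominators are products of linear forms defined over $\Q$.
\item[(L3)] After expansion at $z=0$,
$$
\big(L(\tau)\gamma\big)_\lambda=e^{\mathsf{c}_\lambda/z}\,R_\lambda(\gamma)\,,
$$
where $\mathsf c_\lambda$ is independent of $z$ and $R$ is an invertible
matrix of power series in $z$. At $z=0$, the ratios
$R_\lambda(\gamma)/R_\lambda(1)$ are the characters of the quantum ring.
\end{enumerate}

Let $V=\Hilb_n(\C^2)$. Its cohomology is $\cF_n\otimes\C[t]$, where
$\cF_n$ has the Nakajima basis $p_\mu=\prod\alpha_{-\mu_i}v_\emptyset$,
indexed by the $p(n)$ partitions of $n$. For a permutation $g\in S_n$
of cycle type $\mu$, put $p_g=p_\mu$, and let $\ell(g)$ be the number
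of cycles. The unit is $p_{\rm id}/n!$. Throughout the paper,
$$
\zeta=-q\,.
$$
By Theorem 1 of \cite{OP1}, quantum multiplication by $D$ is given by
\begin{equation}\label{MD}
-\MM_D\,p_g=(t_1+t_2)\,\mathsf e(g)\,p_g
-t_1t_2\sum_{s\text{ splits}}p_{sg}+\sum_{s\text{ joins}}p_{sg}\,.
\end{equation}
The sums are over transpositions which split a cycle of $g$ or join
two cycles, and
$$
\mathsf e(g)=\sum_{k\in\mu}\left[\binom k2+\frac{k^2\zeta^k}{1-\zeta^k}
-\frac{k\zeta}{1-\zeta}\right].
$$
The operator $\MM_D$ is regular at $\zeta=1$. Its eigenvalues are
generically distinct by Section 4.1 of \cite{OP1}. We write the
quantum differential equation at $z=-1$, for a covector $\Psi$:
\begin{equation}\label{qde}
q\frac{d}{dq}\Psi(\gamma)=-\Psi(\MM_D\gamma)\,.
\end{equation}
A basis of solutions is
\begin{equation}\label{Psil}
\Psi_\lambda(\gamma)=q^{-D|_\lambda}\,\Gamma_\lambda\,(L\gamma)_\lambda\big|_{z=-1}\,.
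\end{equation}

\subsection{The family $\CM_n$}\label{s_fam}

Let $O$ be the local ring of the $\zeta$-line at $\zeta=1$. Consider
the equation
\begin{equation}\label{eq}
XY-\zeta\,YX=vw
\end{equation}
for $n\times n$ matrices $X,Y$, a column $v$, and a row $w$. Let
$A_n^+$ be the $O$-algebra of $GL_n$-invariant functions on the
scheme of solutions, graded by total degree. For $\zeta=1$, the
scheme is a reduced complete intersection with quotient $\Sym^n\C^2$,
see \cite{GG}. Hence $A_n^+$ is a domain, flat over $O$. Put
$$
A_n=A_n^+\big[(\det X\det Y)^{-1}\big]\,,\qquad \CM_n=\Spec A_n\,.
$$

Let $\tCM_n$ be the quotient of the locus where $X,Y$ are invertible
and $v$ is cyclic. It is projective over $\CM_n$. It is also smooth
over $O$, because a matrix $Z$ orthogonal to the image of the
differential of \eqref{eq} satisfies
$$
Zv=0\,,\quad ZX=\zeta XZ\,,\quad YZ=\zeta ZY\,,
$$
and so vanishes. The special fiber of $\tCM_n\to\CM_n$ is the
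Hilbert-Chow morphism of $U$. The generic fibers agree, since
invertible $k\times k$ matrices with $XY=\zeta YX$ exist only for
$\zeta^k=1$.

Solutions of \eqref{eq} can be glued. Let $\bn=(n_a)$ have sum $n$.
Take solutions $(X_a,Y_a,v_a,w_a)$ of sizes $n_a$ such that
$x\ne x',\zeta x'$ whenever $x,x'$ are eigenvalues of different $X_a$.
Let $X,v,w$ be the direct sums. Let $Y$ have diagonal blocks $Y_a$,
and determine its other blocks by
\begin{equation}\label{syl}
X_aY_{ab}-\zeta\,Y_{ab}X_b=v_aw_b\,.
\end{equation}
We obtain a map $\varphi$ from an open subset of
$\prod\Spec A^+_{n_a}$ to $\Spec A_n^+$. It is \'etale: a point of
the source is a point of the target together with a coprime
factorization of the characteristic polynomial of $X$.

When all $n_a=1$, gluing gives coordinates
\begin{equation}\label{chart}
X=\text{diag}(x_i)\,,\qquad Y_{ij}=y_i\,\frac{(1-\zeta)\,x_i}{x_i-\zeta x_j}
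\end{equation}
on the generic fiber. By Cauchy's determinant formula,
$$
\det Y=\Delta\prod_i y_i\,,\qquad \Delta=\prod_{i<j}\Delta_{ij}\,,\qquad
\Delta_{ij}=\frac{\zeta\,(x_i-x_j)^2}{(x_i-\zeta x_j)(\zeta x_i-x_j)}\,.
$$
The residue of $dX\,dY\,dv\,dw$ along \eqref{eq} descends to a nowhere
vanishing relative volume form on $\tCM_n$. In the coordinates
\eqref{chart}, it equals $\prod_{i\neq j}\frac{x_i-x_j}{x_i-\zeta x_j}\,dx\,dy$
up to sign. Dividing by $\det X\det Y$, we see that
$$
\Omega=\prod_i\frac{dx_i\wedge dy_i}{x_iy_i}
$$
is a nowhere vanishing form on $\tCM_n$. For any $\bn$,
\begin{equation}\label{pull}
\varphi^*\Omega=\prod_a\Omega_a\,,\qquad
\varphi^*\det Y=\Delta_\bn\prod_a\det Y_a\,,
\end{equation}
where $\Delta_\bn$ is the product of the $\Delta_{ij}$ over pairs from
different blocks.

The torus $U$ acts on $\CM_n$ by scaling $X$ and $Y$. The involution
$(X,Y)\mapsto(Y^t,X^t)$ preserves $\Omega$ up to sign. The substitutions
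$$
(X,Y)\mapsto(X,YX)\,,\qquad (X,Y)\mapsto(XY,Y)
$$
generate an action of $SL_2(\Z)$, because inner automorphisms of the
free group act trivially on traces. The first preserves $\Omega$ by
\eqref{chart}, and the second is conjugate to the first under the
involution. The functions $P_b$ form the $SL_2(\Z)$-orbit of $\tr X$.

\subsection{The plane}

For a potential $W$, we write
$$
W_t=W-t_1\log\det X-t_2\log\det Y\,.
$$
The potential of the plane is $W=\tr X+\tr Y$. Let $\cH$ be the space
of forms
$$
f\,e^{-W_t}\,\Omega\,,\qquad f\in A_n\otimes_O\C(q,t)\,,
$$
modulo exact forms. It is a finite dimensional vector space over
$\C(q,t)$ with a Gauss-Manin connection.

\begin{Theorem}\label{T1}
There is an isomorphism
$$
\kappa:\cH\to\cF_n\otimes\C(q,t)\,,\qquad\kappa(1)=1\,,
$$
which carries the Gauss-Manin connection to $q\frac d{dq}-\MM_D$. It maps
$A_n$ into $\cF_n\otimes\C(q)\otimes\C(t)$. The function $W_t$ has
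exactly $p(n)$ critical points on the generic fiber, all nondegenerate.
\end{Theorem}

The periods of the plane are therefore the functionals
$$
Z_\lambda(f)=\Psi_\lambda(\kappa f)\,.
$$
For each $f$, the vector $\kappa f$ is found by finitely many
integrations by parts.

\subsection{Periods of a toric surface}\label{s_per}

Let $S$ be a nonsingular projective toric surface, with the $b_i$
ordered counterclockwise. Let $D_i$ be the toric divisors. At a fixed
point $\sigma=(b_i,b_{i+1})$ of $S$, the tangent weights
$t^\sigma=(D_i|_\sigma,D_{i+1}|_\sigma)$ are the coordinates of $t$ in
the basis $b_i,b_{i+1}$.

Let $V=\Hilb_n(S)$ with $n\ge2$. A fixed point of $V$ is a collection of
partitions $\lambda=(\lambda^\sigma)$. Let $n_\sigma=|\lambda^\sigma|$.
The divisors of $V$ induced by the $D_i$ satisfy
$D_i|_\lambda=\sum_\sigma n_\sigma D_i|_\sigma$. We use the variables
$$
\sq^d=q^{D\cdot d}\prod_iQ_i^{D_i\cdot d}=q^{D\cdot d}Q^\beta\,,\qquad
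\sq^{-p|_\lambda}=q^{-D|_\lambda}\prod_iQ_i^{-D_i|_\lambda}\,,
$$
where $\beta\in H_2(S,\Z)$ is the class swept out by $d$.

Fix a general real ample class $\sum h_iD_i$ on $S$, and let $Q_i$ have
{\em order} $h_i$. For a ring $k$, let $k\{Q\}$ be the ring of series
$$
\sum_{\beta\in H_2(S,\Z)}c_\beta\,Q^\beta\,,\qquad c_\beta\in k((q))\,,
$$
with finitely many terms below any given order. The sign $\equiv$
denotes equality up to terms of positive order. Let
$m_\sigma=(\xi_\sigma,\eta_\sigma)$ be the vertices of the polygon
$\langle m,b_i\rangle\le h_i$. We choose the basis of $\Z^2$ so that
the $\xi_\sigma$ are distinct.

Given $\bn=(n_\sigma)$, scale the factor $\CM_{n_\sigma}$ by the point
$\bx_\sigma\in U$ at which
$$
Q_i\,\bx^{b_i}=Q_{i+1}\,\bx^{b_{i+1}}=1\,,
$$
and then glue. Since the $\xi_\sigma$ are distinct, all denominators in
\eqref{syl} can be expanded. Thus $\varphi^*f$ becomes a series in $Q$
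with coefficients in $\bigotimes A_{n_\sigma}$, and $\Delta_\bn\equiv1$.
Let $W_\sigma$ be the function $P_{b_i}+P_{b_{i+1}}$ on $\CM_{n_\sigma}$.

\begin{Lemma}\label{lead}
We have $\varphi^*W=\sum_\sigma W_\sigma+W_+$ with $W_+\equiv0$.
\end{Lemma}

\begin{proof}
Let $b=b_i=(c,k)$. Since the $\xi_\sigma$ are distinct, $k\ne0$. Suppose
$k>0$. By \cite{OZ},
$$
P_b=\tr\prod_{j=1}^kX^{c_j}Y\,,\qquad c_j=\frac ck-\theta_j+\theta_{j-1}\,,
$$
where $\theta_j$ is the fractional part of $jc/k$. Call the negative of
the order the {\em size}. Scale $v_\sigma$ and $w_\sigma$ equally. By
\eqref{syl}, the block $Y_{\sigma\sigma'}$ has size at most
$$
\tfrac12\big(\eta_\sigma+\eta_{\sigma'}-|\xi_\sigma-\xi_{\sigma'}|\big)\,.
$$
The trace is a sum over closed walks $\sigma_1,\dots,\sigma_k$ on the
blocks. Put $\delta_j=\xi_{\sigma_{j+1}}-\xi_{\sigma_j}$. Summation by
parts bounds the size of a term by
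$$
\frac1k\sum_j\langle m_{\sigma_j},b\rangle+\sum_j\theta_j\delta_j
-\frac12\sum_j|\delta_j|\ \le\ h_i-\frac1{2k}\sum_j|\delta_j|\,.
$$
Here we used $\sum\delta_j=0$ and $0\le\theta_j\le1-\frac1k$. So only the
constant walks at the two ends of the $i$th edge contribute to
$Q_iP_b$ in order $0$.

For $k<0$, note that $(X,Y^{-1})$ solves \eqref{eq} with $\zeta^{-1}$ in
place of $\zeta$. By Cauchy's formula,
$(Y^{-1})_{jj}=y_j^{-1}\prod_{l\ne j}\Delta_{jl}^{-1}$. Hence this solution
is glued from blocks $(X_\sigma,Y_\sigma^{-1}g_\sigma(X_\sigma))$ with
$g_\sigma\equiv1$, and the same estimate applies.
\end{proof}

An element of $SL_2(\Z)$ identifies $W_\sigma$ with the potential of
the plane. Let $Z_{\lambda^\sigma}$ be the corresponding period on
$A_{n_\sigma}$, with parameters $t^\sigma$. In view of \eqref{pull},
the expansion of \eqref{per} at $\lambda$ is
\begin{equation}\label{defZ}
Z_\lambda(f)=\prod_iQ_i^{-D_i|_\lambda}\ \Big(\bigotimes_\sigma Z_{\lambda^\sigma}\Big)
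\Big(\varphi^*f\ e^{-W_+}\,\Delta_\bn^{t_2}\Big)\,.
\end{equation}
Each coefficient in $Q$ is a finite sum of products of periods of the plane.

Let $U$ act on $Q_i$ with weight $-b_i$, and let
$\cA\subset A_n[Q_1^{\pm1},\dots,Q_r^{\pm1}]$ be the ring of
invariants. It contains $W$. For $f\in\cA$, define the vector $I(f)$ by
\begin{equation}\label{defI}
Z_\lambda(f)=\sq^{-p|_\lambda}\,\Gamma_\lambda\,I_\lambda(f)\,,\qquad
I_\lambda(f)\in\C(t)\{Q\}\,.
\end{equation}
This is the value at $z=-1$. We restore $z$ by homogeneity: the
variables $t_i,z,Q_i$ have degree 1, and $I(f)$ has the degree of $f$ in
$Q$. The integrand then becomes $f\,e^{W_t/z}$.

\subsection{Main theorem}

\begin{Theorem}\label{T2}
Let $S$ be a nonsingular projective toric surface and $V=\Hilb_n(S)$.
\begin{enumerate}
\item[\rm(i)] At $z=-1$, the span over $\C[t]\{Q\}$ of the vectors
$I(f)$, $f\in\cA$, is $L\big(H^*_T(V)\{Q\}\big)$.
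\item[\rm(ii)] There is a class $\tau\equiv0$ in $H^*_T(V)\{Q\}$ such that
$$
I(f)=L(\tau)\,v_f\,,\qquad v_f\in H^*_T(V)[z]\{Q\}\,,
$$
for all $f\in\cA$, and $v_1\equiv1$. In particular, $zI(1)$ lies on
Givental's cone of $V$.
\item[\rm(iii)] There are distinct critical points $\mathsf p_\lambda$ of $W_t$,
indexed by $V^T$, such that the eigenvalues of $v_f*_\tau v_1^{-1}$ at
$z=0$ are the values $f(\mathsf p_\lambda)$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{C1}
The periods \eqref{defZ} determine all genus 0 Gromov-Witten invariants
of $\Hilb_n(S)$, for every nonsingular projective rational surface $S$.
\end{Corollary}

\begin{Corollary}\label{C2}
Let $S$ be a toric del Pezzo surface, and expand with respect to a
class close to $-K_S$. Then $\tau$ is a scalar, and $e^{-\tau/z}I(1)$ is
the small $J$-function of $\Hilb_n(S)$. For $\PP^2$ and
$\PP^1\times\PP^1$, we have $\tau=0$.
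\end{Corollary}

\section{Proof of Theorem \ref{T1}}

\subsection{An Euler integral}\label{s_euler}

We view $g\in S_n$ as a matrix by $(gx)_i=x_{g(i)}$. Define
$$
l_i=x_i-\zeta x_{g(i)}\,,\qquad E_g=\prod_i\frac{x_i}{l_i}\,,\qquad
F_g=\det(1-\zeta g)\,E_g\,.
$$
Thus $\bigwedge d\log l_i=F_g\bigwedge d\log x_i$.

\begin{Lemma}\label{euler}
For $0<q<1$ and $\Re t_1,\Re t_2\gg0$, the formula
$$
\Psi_+(p_g)=\Gamma(t_2)^n\,t_2^{\,n-\ell(g)}\int_{\R_+^n}
F_g\ \Delta^{t_2}\prod_ix_i^{t_1}e^{-x_i}\frac{dx_i}{x_i}
$$
defines a solution of \eqref{qde}.
\end{Lemma}

\begin{proof}
Let a dot denote the lift of $\zeta\frac\partial{\partial\zeta}$ which fixes
all $l_i$. Explicitly,
$$
\dot x=Gx\,,\qquad G=\frac{\zeta g}{1-\zeta g}\,.
$$
Subtract $\frac\zeta{1-\zeta}$ times the Euler field in $x$. The resulting
field preserves $\sum x_i$ and $\bigwedge d\log l_i$. We have
$$
\Delta=(1-\zeta)^n\,K\prod_i x_i\,,\qquad K=\det\Big(\frac1{x_i-\zeta x_j}\Big)\,.
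$$
By Stokes' theorem, $q\frac d{dq}$ acts on the integral by inserting
\begin{equation}\label{ins}
(t_1+t_2)\Big(\sum_i\frac{\dot x_i}{x_i}-\frac{n\zeta}{1-\zeta}\Big)+t_2\,\frac{\dot K}K\,.
\end{equation}
Let $\sim$ denote equality after symmetrization in $x$. We claim
\begin{align}
F_g\,\frac{\dot K}K&\sim\sum_sF_{sg}\,,\label{id1}\\
F_g\sum_i\frac{\dot x_i}{x_i}&\sim\sum_{k\in\mu}
\left[\binom k2+\frac{k^2\zeta^k}{1-\zeta^k}\right]F_g
-\sum_{s\text{ splits}}F_{sg}\,,\label{id2}
\end{align}
where the first sum is over all transpositions. Substitution in
\eqref{ins} then gives \eqref{MD}.

We prove \eqref{id1}. For $s=(ij)$, put
$$
a=l_i\,,\quad d=l_j\,,\quad b=x_i-\zeta x_{g(j)}\,,\quad c=x_j-\zeta x_{g(i)}\,.
$$
Then $a+d=b+c$, so $bc-ad=(b-a)(c-a)$ and $\dot b=-\dot c$. Cauchy's
formula reads
$$
K=\pm\prod_il_i^{-1}\prod_s\Big(1-\frac{ad}{bc}\Big)\,.
$$
The logarithmic derivative of the factor indexed by $s$ is $\frac{ad}{bc}$
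times that of
$$
(b-a)(c-a)=\zeta\,(x_{g(i)}-x_{g(j)})(x_j-x_i)\,.
$$
Also $E_g\frac{ad}{bc}=E_{gs}$. After reindexing the contribution of $b-a$,
$$
E_g\,\frac{\dot K}K=\sum_{s=(ij)}\Big[E_{sg}+(E_{sg}+E_{gs})\,
\frac{\dot x_i-\dot x_j}{x_i-x_j}\Big]\,.
$$
The function $E_{sg}+E_{gs}$ is symmetric in $x_i,x_j$. Averaging over $s$
replaces the last fraction by the constant $\frac12e^tGe$, where
$e=e_i-e_j$. The bracket is therefore equivalent to $(1+e^tGe)E_{sg}$.
Since $s=1-ee^t$,
$$
\det(1-\zeta g)\,(1+e^tGe)=\det(1-\zeta gs)\,,
$$
and \eqref{id1} follows.

Both sides of \eqref{id2} are sums over the cycles of $g$, so we may
assume that $g$ is a $k$-cycle. Put $r_i=\zeta x_{g(i)}/x_i$. As power series,
$$
F_g=\sum_{\min h=0}r^h\,,\qquad
\sum_i\frac{\dot x_i}{x_i}=\sum_i\sum_{m\ge1}r_i\,r_{g(i)}\cdots r_{g^{m-1}(i)}\,,
$$
where $h$ assigns nonnegative integers to the edges $i\to g(i)$. Consider
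the coefficient of $r^h$ in the product. If $\min h>0$, each $i$ and each
residue of $m$ modulo $k$ contribute once. These terms add up to
$\frac{k^2\zeta^k}{1-\zeta^k}F_g$. If $\min h=0$, removing the edges of weight 0
cuts the cycle into paths with $k_1,\dots,k_p$ vertices, and the
coefficient is
$$
\sum_a\binom{k_a}2=\binom k2-\sum_{a<b}k_ak_b\,.
$$
Now sum over all $k$-cycles $g$. The monomial $r^h$ depends only on the
weighted paths, and these close up to a cycle in $(p-1)!$ ways. They also
close up in $(p-1)!$ ways to a pair of cycles separating two given
paths $a,b$. A pair of cycles of lengths $k',k''$ occurs $k'k''$ times in
the form $sg$. Hence the terms $k_ak_b$ add up to $\sum_g\sum_sF_{sg}$,
which proves \eqref{id2}.
\end{proof}

\subsection{Irreducibility}

\begin{Lemma}\label{irr}
The monodromy of \eqref{qde} is irreducible for general $t$.
\end{Lemma}

\begin{proof}
Reducibility is a closed analytic condition on $t$. Suppose it holds
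everywhere. We may pass to the equation for vectors. Let $t=(a+\hbar,-a)$ with $a$
irrational, and let $F\subset\cF_n$ be a limit of proper nonzero invariant
subspaces at $\zeta=1$ as $\hbar\to0$.

For $\hbar=0$, the operator $\MM_D$ is a constant diagonalizable matrix
$\MM^0$ with eigenvalues in $a\Z$. Since $F$ is invariant under
$e^{2\pi i\MM^0}$, it is invariant under $\MM^0$. The monodromy around a
primitive $m$th root of unity $\zeta_0$, where $2\le m\le n$, is
$$
1+2\pi i\,\hbar\ \zeta_0^{-\MM^0}\Big(\sum_{m|k}\alpha_{-k}\alpha_k\Big)\zeta_0^{\MM^0}
+O(\hbar^2)\,.
$$
So $F$ is invariant under the operators $\sum_{m|k}\alpha_{-k}\alpha_k$. These
are diagonal and separate the $p_\mu$. Thus $F$ is spanned by some of the
$p_\mu$. Splitting and joining connect all partitions, a contradiction.
\end{proof}

\subsection{Critical points}

\begin{Lemma}\label{rank}
The Jacobian ring $\Jac$ of $W_t$ on the generic fiber is reduced, and
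$$
\dim\cH\le\dim\Jac\le p(n)\,.
$$
\end{Lemma}

\begin{proof}
Let $\Theta$ be the graded module of $O$-derivations $\xi$ of $A_n^+$ for which
$$
\xi\log\det X\,,\qquad\xi\log\det Y\,,\qquad\dv_\Omega\xi
$$
lie in $A_n^+$. Its formation commutes with \'etale base change. It generates
all vector fields on the generic fiber of $\CM_n$. Let
$J_t\subset A_n^+[t]$ be the ideal generated by the functions $\xi W_t$.

Take a point of the special fiber $\Sym^n\C^2$. Group its $n$ points by the
coordinate $x$, and consider the corresponding gluing map. By \eqref{pull},
the field $\xi$ which scales $(X_a,w_a)$ is a local section of $\Theta$. Since
$\Delta_\bn=1$ for $\zeta=1$, the value of $\xi W_t$ at our point is
$n_a(x-t_1)$. The same holds for $y$. Hence, on the special fiber, $J_t$
vanishes only at the $n$-fold point $(t_1,t_2)$.

In particular, the graded ring $A_n^+/J_0$ is finite over $O$. By the graded
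Nakayama lemma,
$$
B=A_n^+[t,z]\,\big/\,\{z\dv_\Omega\xi+\xi W_t\ :\ \xi\in\Theta[t,z]\}
$$
is finite over $O[t,z]$. We have $B/zB=A_n^+[t]/J_t$. Extend scalars to the
local ring $O'$ of the $\zeta$-line over $\C(t)$. Then $\det X\det Y$ is a unit
in $B/zB$, as it is a unit on the special fiber. So the generic fiber of
$B/zB$ is $\Jac$.

The space $\cH$ is spanned by $(\det X\det Y)^{-k}A_n^+$ for some $k$.
Translating $t$, we see that it is spanned by $A_n^+$. By homogeneity and
semicontinuity, $\dim\cH\le\rk B\le\dim\Jac$.

The closure of $\Spec\Jac$ in $\tCM_n\otimes O'$ is proper and flat over $O'$.
Its special fiber lies in the critical scheme of $W_t$ on $\Hilb_n(U)$, over
the $n$-fold point $(t_1,t_2)$. In Morse coordinates at $(t_1,t_2)$, the
function $W_t$ is $\sum x_iy_i$ plus a constant. This is the moment map of the
antidiagonal torus on $\Hilb_n(\C^2)$, which has $p(n)$ isolated fixed points.
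The special fiber thus consists of at most $p(n)$ reduced points, and so does
the generic fiber.
\end{proof}

\subsection{The isomorphism}

In the coordinates \eqref{chart}, put
$$
Z_+(f)=\frac1{n!}\int_{x_i,y_i>0}f\,e^{-W_t}\,\Omega\,,\qquad 0<q<1\,.
$$
For $\Re t_i\gg0$, the integrand vanishes to high order along $x_i=0$, $y_i=0$,
and $x_i=x_j$. So $Z_+$ is a horizontal map from $\cH$ to the germs of
meromorphic functions of $q,t$ for $\Re t_i\gg0$. Integration over $y$ gives
$$
Z_+(1)=\Psi_+(1)\ne0\,.
$$
By Lemma \ref{irr}, the map $\Psi_+$ is injective on $\cF_n\otimes\C(q,t)$, and
its image is generated by $\Psi_+(1)$ under $\frac d{dq}$. The image of $Z_+$
therefore contains that of $\Psi_+$. By Lemma \ref{rank}, the two images agree,
$Z_+$ is injective, and $\dim\Jac=p(n)$. We set $\kappa=\Psi_+^{-1}Z_+$.

Over a Zariski open subset of the $q$-line, the family has a compactification
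with relative normal crossing boundary to which $W$ extends as a map to $\PP^1$.
This subset does not depend on $t$. Over it, the twisted de Rham cohomology
with coefficients in $\C(t)$ is a vector bundle with connection. A horizontal
rational map between such bundles has no poles. Hence the denominator of
$\kappa f$, for $f\in A_n$, is a polynomial in $q$ times a polynomial in $t$.
This completes the proof of Theorem \ref{T1}. \qed

\begin{Lemma}\label{phase}
Restore $z$ so that the integrand is $e^{W_t/z}$. Then
$Z_\lambda(f)/Z_\lambda(1)$ lies in $\C(t)[[z]]((q))$ for $f\in A_n$. It is the
normalized stationary phase expansion at a critical point of $W_t$, and distinct
partitions give distinct points.
\end{Lemma}

\begin{proof}
Each critical point gives a horizontal functional of the form $e^{c/z}$ times
a Laurent series in $z$. These $p(n)$ functionals are independent, since their
leading terms are evaluations at distinct points. The eigenvalues of $\MM_D$
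are distinct, so the equation diagonalizes formally at $z=0$. Up to scalars, it
has just $p(n)$ solutions of this form. By (L3), they are the $\Psi_\lambda$.
The order of the pole in $q$ is bounded by Theorem \ref{T1}.
\end{proof}

\section{Proof of Theorem \ref{T2}}

\subsection{Regular vectors}

Let $V=\Hilb_n(S)$. Until Section \ref{s_mm}, we set $z=-1$.

Consider a series of monomials in $\sq$ whose exponents are affine functions
of $t$ and whose coefficients are meromorphic in $t$. Given a point $t^0$,
group the terms according to the value of the exponent at $t^0$. In our
series, each group is finite. The series is {\em regular at $t^0$} if the sum
of each group is holomorphic at $t^0$ for all values of $\log\sq$. It is
{\em regular} if it is regular at all $t^0\in\Q^2$. Products of regular series
are regular.

A vector $I=(I_\lambda)$ with entries in $\C(t)\{Q\}$ is {\em regular} if its
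coefficients have poles only on lines defined over $\Q$, and if the series
\begin{equation}\label{cc}
\sum_\lambda E|_\lambda\ \sq^{-p|_\lambda}\,\Gamma_\lambda\,I_\lambda
\end{equation}
is regular for every $E\in K_T(V)$.

\begin{Lemma}\label{gamma}
The regular vectors are exactly the elements of $L\big(H_T^*(V)\{Q\}\big)$.
\end{Lemma}

\begin{proof}
We first show that $L\gamma$ is regular for $\gamma\in H^*_T(V)$. The condition
on poles is (L2). Fix $t^0\in\Q^2$ and an integer $m>1$ with $mt^0\in\Z^2$. Let
$\C^*$ act on $V\times(\C^2\setminus0)$ by
$$
s\cdot(x,a,b)=(s^{-mt^0}x,\ s^ma,\ sb)\,.
$$
The quotient stack is a $V$-bundle over $\PP(m,1)$. It carries an action of
$T\times\C^*$, where the second factor scales $a$ with weight $z$. The fiber
$V_0=\{a=0\}$ is $V$, with equivariant parameter $t$. The fiber
$V_\infty=\{b=0\}$ is $[V/\mu_m]$, with parameter $t+zt^0$.

Consider genus 0 twisted stable maps \cite{AGV} in the class of a section. We
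take an ordinary marking in $V_0$ with insertion $\gamma$, and an orbifold
marking with insertion $\varepsilon\in H_T^*(V^{\mu_m})$. Apply virtual
localization \cite{GP} for the subgroup $t+zt^0=0$, which fixes $V_\infty$ and
rotates the base. The node joining the section to a component in $V_\infty$ has
nonzero weight. So the fixed maps with no such component form an open and closed
part of the fixed locus. Their contribution is an integral over a proper stack,
with denominators which do not vanish on the subgroup. At $z=-1$, it is
holomorphic at $t^0$.

We compute this contribution by localization for the full torus, as in the
proof of the intertwining property of shift operators in \cite{I2}. A fixed map
is the constant section through some $\lambda$ with a curve of degree $d$
attached in $V_0$. Its degrees are $d-p|_\lambda(t^0)$. The attached curves
contribute the coefficient $(L\gamma)_{\lambda,d}$. The section has normal bundle
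$\bigoplus_w\cO(-m\,w(t^0))$. The sections of a summand have weights $w-jz$ with
$0\le j\le-w(t^0)$. At $z=-1$, and for either sign of $w(t^0)$, the summand
contributes
$$
\frac{\Gamma(w)}{\Gamma\big(1-\{-w(t^0)\}+w(t-t^0)\big)}\,,
$$
where the braces denote the fractional part. The product of the denominators is
the restriction of a characteristic class $\widehat\Gamma$ of the
$\mu_m$-eigenbundles of $TV$ on $V^{\mu_m}$. We conclude that
$$
\sum_{d-p|_\lambda(t^0)\text{ fixed}}(L\gamma)_{\lambda,d}\ \Gamma_\lambda\
\frac{\varepsilon|_\lambda}{\widehat\Gamma|_\lambda}
$$
is holomorphic at $t^0$. Expanded in $t-t^0$, the functions $E|_\lambda$ and
$\sq^{-p|_\lambda(t-t^0)}$ are also restrictions of classes on $V^{\mu_m}$.
Taking for $\varepsilon$ their product with $\widehat\Gamma$ proves regularity.

Conversely, let $I$ be regular and let $\gamma$ be homogeneous. By (L1),
$$
(\gamma,L^{-1}I)=\sum_\lambda\frac{(L\gamma)_\lambda\big|_{z=1}\ I_\lambda}{\prod w}\,.
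$$
Put $Z_\lambda=\sq^{-p|_\lambda}\Gamma_\lambda I_\lambda$. Let $Z'_\lambda$ be the
same expression for $L\gamma$, with $t$ replaced by $-t$ and each $\log Q_j$ by
$\log Q_j+\pi i$. We have $c_1(V)=\sum D_j$ and
$\Gamma(w)\Gamma(-w)=-\pi/(w\sin\pi w)$. By homogeneity, the pairing is a
constant multiple of
$$
\sum_\lambda\Lambda_\lambda\,Z'_\lambda Z_\lambda=
\sum_a\Big(\sum_\lambda E_a|_\lambda\,Z'_\lambda\Big)
\Big(\sum_\lambda E^a|_\lambda\,Z_\lambda\Big)\,.
$$
Here $E_a$ and $E^a$ are dual bases of $K_T(V)$ for the pairing
$\chi(E\otimes E')$, which exist by the Bia{\l}ynicki-Birula decomposition. The
right side is regular. So the coefficients of $(\gamma,L^{-1}I)$ are holomorphic
at all rational points. They are rational functions with poles only on rational
lines, hence polynomials.
\end{proof}

\subsection{Expansion at $q=-1$}

Put $u=\zeta-1$. For a partition $\mu$ of $n$ with $\ell$ parts, let
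$$
i_\mu:U^\ell\to\Sym^nU\,,\qquad(\bx_1,\dots,\bx_\ell)\mapsto\sum\mu_j[\bx_j]\,.
$$
We will expand integrals over $\CM_n$ in terms of integrals over the $U^\ell$.

Embed $\CM_n$ in $\mathsf B\times\Spec O$, where $\mathsf B$ is the product of an
affine space and a torus. We include $\det X$, $\det Y$, and the terms of the
potential among the coordinates. Consider differential operators along $i_\mu$
from functions on $\mathsf B$ to top forms on $U^\ell$. Such an operator is
{\em exact} if it factors through the de Rham differential.

\begin{Lemma}\label{sect}
There are series $\rho_\mu=\sum_ku^k\rho_{\mu,k}$ of such operators, defined
modulo exact ones, with the following properties.
\begin{enumerate}
\item[\rm(a)] For $\Phi=fe^{-W_t}$, the class of $\rho_\mu(\Phi)$ modulo exact
forms depends only on the class of $\Phi\,\Omega$ on the generic fiber. The
resulting map commutes with $\frac d{du}$.
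\item[\rm(b)] The first nonzero coefficient of $\rho_\mu$ is
$\Phi\mapsto i_\mu^*\Phi\,\prod\frac{dx_j\wedge dy_j}{x_jy_j}$.
\item[\rm(c)] The $\rho_\mu$ are invariant under $U$ and $SL_2(\Z)$. If $\mu$ is
divided into partitions $\mu^a$ of sizes $n_a$, then
$$
\rho_\mu=\Big(\bigotimes_a\rho_{\mu^a}\Big)\circ\varphi^*
$$
on the open subset of $U^\ell$ where different groups have different $x$-coordinates.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $N$ be the direct image of the right $\mathcal D$-module of top forms on
$\tCM_n$. The Hilbert-Chow morphism is semismall, so $\tCM_n\to\CM_n$ is small.
Hence $N$ is the simple $\mathcal D$-module which computes the intersection
cohomology of $\CM_n$. The form $\Omega$ gives a section $\delta$ of $N$.

By base change and the decomposition theorem of \cite{GS},
$$
N/uN=\bigoplus_\mu N_\mu\,.
$$
Here $N_\mu$ is the $\Aut(\mu)$-invariant part of the direct image of top forms
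under $i_\mu$. The $N_\mu$ are simple and have distinct supports. Their sections
are differential operators as above, modulo exact ones. The Taylor map
\begin{equation}\label{taylor}
N\to(N/uN)[[u]]\,,\qquad\nu\mapsto\sum_k\frac{u^k}{k!}\,\big(\partial_u^k\nu\bmod u\big)
\end{equation}
commutes with $\mathcal D_{\mathsf B}$, $u$, and $\partial_u$. Let $\rho_\mu$ be the
component in $N_\mu[[u]]$ of the image of $\delta$. It is nonzero because $\delta$
generates $N$. Tensoring \eqref{taylor} with $\cO_{\mathsf B}\,e^{-W_t}$ over
$\mathcal D_{\mathsf B}$ gives (a).

The section $\delta$ is annihilated by the ideal of $\CM_n$ and by all vector
fields preserving $\Omega$. Among these are the fields
$Y\mapsto Y+\epsilon\,YX^k$ and their conjugates under $SL_2(\Z)$. At $u=0$, they
give the Hamiltonian fields of all power sums, and power sums generate the
functions on $\Sym^nU$. So the leading coefficient of $\rho_\mu$ is annihilated
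by the ideal of $\Sym^nU$ and by all Hamiltonian fields. By the theorem of Etingof
and Schedler \cite{ES}, the $\mathcal D$-module defined by these relations is
$\bigoplus_\mu N_\mu$. Hence such a section of $N_\mu$ is unique up to a scalar.
The operator in (b) is one, and we rescale $\rho_\mu$ to agree with it.

The module $N$, the section $\delta$, and the map \eqref{taylor} are compatible
with products over $O$ and with \'etale maps preserving $\Omega$. The two sides of
each identity in (c) are thus projections of one series to the same simple
summand. They are proportional, and by (b) they are equal.
\end{proof}

\subsection{The connection formula}

We return to the plane. Put
$$
G_\mu(t)=\prod_{k\in\mu}k^{-k(t_1+t_2)}\,\Gamma(kt_1)\,\Gamma(kt_2)\,,
$$
and let $\Psi^\mu$ be the solution of \eqref{qde} with
$\Psi^\mu(p_\nu)=\delta_{\mu\nu}G_\mu$ at $\zeta=1$. We need two results of \cite{OP2}.

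First, by Theorems 1 and 3 there, the monodromy matrices in the basis $\Psi^\mu$ are
invariant under integer translations of $t$.

Second, after continuation from $q=0$ to $q=-1$ along the real axis,
\begin{equation}\label{conn}
\Psi_\lambda=\sum_\mu(2\pi i)^{n-\ell(\mu)}\Big(\prod_{k\in\mu}k\Big)\,
\mathsf K_{\lambda\mu}\,\Psi^\mu
\end{equation}
for the branch of $\log q$ fixed there, where
$$
\mathsf K_{\lambda\mu}=\frac{\mathsf P_{\lambda\mu}}{\Lambda_\lambda}
\prod_{k\in\mu}\big(1-e^{-2\pi ikt_1}\big)\big(1-e^{-2\pi ikt_2}\big)\,.
$$
Here $\mathsf P_{\lambda\mu}$ is the equivariant trace of a permutation of type $\mu$
on the fiber of the Procesi bundle at $\lambda$. Indeed, the $\Psi_\lambda$ are dual
to the solutions called $\mathsf Y\mathsf G_{\rm DT}$ in \cite{OP2}. Theorem 4 there
expresses the latter through modified Macdonald polynomials, which are the characters
of the Procesi fibers by \cite{H}. Their orthogonality gives \eqref{conn}. See also \cite{PT}.

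Define formal periods by termwise integration,
$$
Z^\mu(f)=\int_{\R_+^{2\ell}}\rho_\mu\big(fe^{-W_t}\big)\ \in\ G_\mu\cdot\C(t)[[u]]\,.
$$
Each coefficient is a $\C[t]$-linear combination of products of Gamma integrals, so
its poles lie on rational lines. By Lemma \ref{sect}(a), the $Z^\mu$ are horizontal
functionals on $\cH$. They are independent, because \eqref{taylor} is surjective modulo $u$.

\begin{Lemma}\label{local}
Let $c(k)=(2\pi ik)^{k-1}/k!$ and $c_\mu=\prod_{k\in\mu}c(k)$. At $q=-1$,
$$
Z_\lambda=\sum_\mu\frac{c_\mu}{|\Aut(\mu)|}\ \mathsf K_{\lambda\mu}\,Z^\mu\,.
$$
\end{Lemma}

\begin{proof}
By Theorem \ref{T1}, we have $Z^\mu=\sum_\nu C_{\mu\nu}\Psi^\nu\kappa$, where $C$ is
invertible and $C_{\mu\nu}\in\C(t)\,G_\mu/G_\nu$. Replacing $t_1$ by $t_1+1$ in
$Z^\mu(f)$ has the same effect as multiplying $f$ by $\det X$. So the monodromy is
periodic in $t_1$ in both bases. By Lemma \ref{irr} and Schur's lemma,
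$$
C(t_1+1,t_2)=s(t)\,C(t)
$$
for a scalar rational function $s$.

Fix a general $t_2$. For a rational function of $t_1$, consider its divisor modulo
integer translations. Let $d_\mu$ be this class for
$$
\frac{G_\mu(t_1+1,t_2)}{G_\mu(t)}=\prod_{k\in\mu}\ \prod_{j=0}^{k-1}\Big(t_1+\frac jk\Big)\,.
$$
It records the number of parts divisible by each integer, so it determines $\mu$.
If $C_{\mu\nu}\ne0$, then $d_\mu-d_\nu$ is the class of $s$. Summing over the factors
of a nonzero term of $\det C$, we find that this class vanishes. Hence $C$ is diagonal.

The leading coefficient of $Z^\mu(1)$ is $G_\mu$ by Lemma \ref{sect}(b). The leading
term of $\Psi^\mu(1)$ comes from $n-\ell(\mu)$ joinings in \eqref{MD}. A $k$-cycle has
$k^{k-2}$ minimal factorizations into transpositions, so
$$
\Psi^\mu(1)=\frac{G_\mu}{|\Aut(\mu)|}\prod_{k\in\mu}\frac{k^{k-2}}{k!}\,u^{k-1}+\dots\,.
$$
This determines $C$, and \eqref{conn} gives the result.
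\end{proof}

\subsection{Regularity of the periods}

\subsubsection{The surface}

For $k\ge1$, $a\in\Z^2$, and a fixed point $\sigma$ of $S$, let $Z^\sigma_{k,a}$ be the
expansion at $\sigma$ of
$$
\int\bx^{kt+a}\exp\Big(-k\sum_jQ_j\bx^{b_j}\Big)\,\frac{dx\,dy}{xy}\,.
$$
That is, we expand the terms with $b_j\notin\sigma$ and integrate over $\R_+^2$.

\begin{Lemma}\label{toric}
For every $G\in K_T(S)$, the series $\sum_\sigma G|_\sigma(kt)\,Z^\sigma_{k,a}$ is regular.
\end{Lemma}

\begin{proof}
We may assume $G=\cO(\sum n_jD_j)$. The term indexed by $\sigma$ is then the sum of the
residues of
$$
\prod_j\Gamma(s_j)\,(kQ_j)^{-s_j}\,e^{2\pi in_js_j}
$$
on the affine space $\sum s_jb_j=kt+a$, at the points where $s_j\in\Z_{\le0}$ for all
$b_j\notin\sigma$. Fix $t^0$ and a value $s^0$ of $s$ at $t^0$. Let $J$ be the set of $j$
with $s_j^0\in\Z_{\le0}$. Near $s^0$, the product is $h(s)/\prod_{j\in J}(s_j-s_j^0)$ with
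$h$ holomorphic. By the localization formula, the residues near $s^0$ add up to
$$
k^{-2}\int_Sh\big(s_1^0+kD_1,\dots,s_r^0+kD_r\big)\prod_{j\notin J}kD_j\,,
$$
with equivariant parameter $t-t^0$. This is holomorphic at $t^0$.
\end{proof}

\subsubsection{The Procesi bundle}

Let $\mu$ be a partition of $n$, and let $\bs=(\sigma_1,\dots,\sigma_\ell)$ assign a fixed
point of $S$ to each part. Let $\mu^\sigma$ consist of the parts assigned to $\sigma$. For
$E\in K_T(V)$, define
$$
E_{\mu,\bs}=\sum_\lambda E|_\lambda\prod_\sigma\mathsf K_{\lambda^\sigma\mu^\sigma}(t^\sigma)\,,
$$
where the sum is over $\lambda$ with $|\lambda^\sigma|=|\mu^\sigma|$.

\begin{Lemma}\label{mckay}
As a function of $\bs$, $E_{\mu,\bs}$ is a linear combination of products
$\prod_jG_j|_{\sigma_j}(\mu_jt)$ with $G_j\in K_T(S)$. The coefficients are Laurent
polynomials in $e^{2\pi it}$.
\end{Lemma}

\begin{proof}
By Haiman's theorem \cite{H}, the reduced fiber product of $V$ and $S^n$ over $\Sym^nS$
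is finite and flat over $V$. Let $g$ be a permutation of type $\mu$, and let
$G_1,\dots,G_\ell$ be equivariant line bundles on $S$. Place $G_j$ on the factors of $S^n$
in the $j$th cycle of $g$. Pull the product back to the fiber product and push it down
to $V$. We obtain a vector bundle $\mathcal P$ with an action of $T$ and $g$. By the
Lefschetz formula, the trace of $g$ on $\chi(V,E\otimes\mathcal P)$ is
$$
\sum_{\bs}E_{\mu,\bs}\prod_j\frac{G_j|_{\sigma_j}}{\Lambda_{\sigma_j}}(\mu_jt)\,.
$$
This sum is therefore a Laurent polynomial. Since line bundles span $K_T(S)$, the same
holds for all $G_j\in K_T(S)$. The Lemma follows by expanding in dual bases of $K_T(S)$.
\end{proof}

\subsubsection{Return to $q=0$}

\begin{Lemma}\label{reg}
The vector $I(f)$ is regular for every $f\in\cA$.
\end{Lemma}

\begin{proof}
Let $W$ be the potential \eqref{W}. Each coefficient in $u$ of $\rho_\mu(fe^{-W_t})$ is a
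Laurent polynomial on $U^\ell$, with coefficients in $\C[t,Q^{\pm1}]$, times
$$
\prod_j\bx_j^{\mu_jt}\exp\Big(-\mu_j\sum_iQ_i\bx_j^{b_i}\Big)\frac{dx_j\,dy_j}{x_jy_j}\,.
$$
Let $Z^{\mu,\bs}(f)$ be obtained by expanding the $j$th integral at $\sigma_j$. Its
coefficients in $u$ are linear combinations of products $\prod_jZ^{\sigma_j}_{\mu_j,a_j}$,
and the combinations do not depend on $\bs$.

By Lemma \ref{sect}(c), the series $Z^{\mu,\bs}(f)$ is also given by \eqref{defZ} with
$Z^{\mu^\sigma}$ in place of $Z_{\lambda^\sigma}$. Indeed, in each order in $u$, the two
integrands differ by an exact form with poles along $x_j=x_l$ for $\sigma_j\ne\sigma_l$.
After scaling, this form expands in $Q$ into exact forms with Laurent polynomial
coefficients, whose integrals vanish. Lemma \ref{local} now gives
\begin{equation}\label{main}
\sum_\lambda E|_\lambda\,Z_\lambda(f)=\sum_\mu\frac{c_\mu}{|\Aut(\mu)|}
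\sum_{\bs}E_{\mu,\bs}\,Z^{\mu,\bs}(f)
\end{equation}
at $q=-1$. By Lemmas \ref{toric} and \ref{mckay}, every coefficient in $u$ of \eqref{main}
is a regular series in $Q$.

Fix $t^0\in\Q^2$, and let $F(q,t)$ be the part of the left side with a given exponent of
$Q$ at $t^0$. By Theorem \ref{T1}, $F$ is a finite sum of products of solutions
\eqref{Psil}, rational functions of $q$, and meromorphic functions of $t$. Clear the
denominators in $q$. There is then a polynomial $b(t)$ such that $bF$ is holomorphic for
$t$ near $t^0$ and $q$ near $[-1,0)$, with a uniformly convergent expansion at $q=0$. All
Taylor coefficients of $bF$ at $q=-1$ are divisible by $b$.

Let $\mathfrak m$ be the ideal of $t^0$, and reduce modulo $(b)+\mathfrak m^k$. By analytic
continuation, $bF$ vanishes identically in this finite dimensional ring. Its expansion at
$q=0$ is a convergent sum $\sum_eq^eP_e(\log q)$, where the $P_e$ are polynomials of bounded
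degree and $e$ runs over the values of the exponents at $t^0$. So every $P_e$ vanishes.
Since $k$ is arbitrary, each group of terms of $bF$ is divisible by $b$. Thus \eqref{cc}
is regular at $t^0$.

The last argument applies at any complex point $t^0$. If $t^0$ lies on no rational line,
Lemma \ref{local} allows us to apply it to a single $Z_\lambda(f)$. Hence the poles of
$I(f)$ lie on rational lines.
\end{proof}

\subsection{The mirror map}\label{s_mm}

We restore $z$. By (L1), the matrix $L(\tau)^{-1}L$ has coefficients in $\C[t,z^{-1}]$.
Lemmas \ref{gamma} and \ref{reg} therefore imply
\begin{equation}\label{laur}
L(\tau)^{-1}I(f)\in H_T^*(V)[z^{\pm1}]\{Q\}
\end{equation}
for every $\tau\equiv0$. It remains to remove the poles at $z=0$.

Let $L_0$ be the part of $L$ with $\beta=0$. Curves with $\beta=0$ lie in fibers of the
Hilbert-Chow morphism. By the product formula \cite{Be}, $L_0$ is the direct sum over
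$\bn$ of the tensor products of the fundamental solutions of the $\Hilb_{n_\sigma}(\C^2)$.
Hence $I(1)\equiv L_01$.

By Lemma \ref{phase}, formula \eqref{defZ} is the stationary phase expansion for a formal
perturbation of a nondegenerate critical point. Let $\mathsf p_\lambda$ be the image of the
perturbed point in $\CM_n$. Then
\begin{equation}\label{wkb}
z\log\frac{I_\lambda(1)}{(L_01)_\lambda}\quad\text{and}\quad\frac{I_\lambda(f)}{I_\lambda(1)}
\qquad\text{lie in }\ \C(t)[[z]]\{Q\}\,,
\end{equation}
and the second ratio equals $f(\mathsf p_\lambda)$ at $z=0$. The points $\mathsf p_\lambda$ are
distinct: the orders of the eigenvalues of $X$ determine $\bn$ and the blocks, and the
leading terms of the blocks determine the $\lambda^\sigma$.

We construct $\tau\equiv0$ and $v\equiv1$ by induction on the order, with $\tau$ independent of
$z$ and $v$ polynomial in $z$. Suppose the lowest term of $I(1)-L(\tau)v$ is
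$Q^\beta L_0\varepsilon$. By \eqref{laur},
$$
\varepsilon\in H_T^*(V)[z^{\pm1}]((q))\,.
$$
By (L3), the vector $L(\tau)v$ has the first property in \eqref{wkb}, as does $I(1)$.
Comparing logarithms, we see that $(L_0\varepsilon)_\lambda/(L_01)_\lambda$ has at most a
simple pole at $z=0$. By (L3) again, so does $\varepsilon$. Write
$\varepsilon=\varepsilon_-/z+\varepsilon_+$, with $\varepsilon_-$ independent of $z$ and
$\varepsilon_+$ polynomial. Add $Q^\beta\varepsilon_-$ to $\tau$ and $Q^\beta\varepsilon_+$ to
$v$. By (L1), the term is removed. Only finitely many exponents occur below any order, so
the process converges to
$$
I(1)=L(\tau)\,v_1\,.
$$
The classes $\tau$ and $v_1$ are homogeneous of degrees 1 and 0.

For general $f$, let $v_f=L(\tau)^{-1}I(f)$. Then
$$
\frac{R_\lambda(v_f)}{R_\lambda(v_1)}=\frac{I_\lambda(f)}{I_\lambda(1)}\,.
$$
By \eqref{wkb}, $v_f$ has no pole at $z=0$. Together with \eqref{laur}, this proves (ii).
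Setting $z=0$ proves (iii).

\subsection{Spanning}

Set $z=-1$. Let $M$ be the module of regular vectors, and let $M'\subset M$ be the span
of the $I(f)$. Homogeneous elements of $\cA$ separate the points $\mathsf p_\lambda$. So some
maximal minor of the matrix $I_\lambda(f)$ is nonzero, and the annihilator
$$
\mathfrak a\subset\C[t]\{Q\}
$$
of $M/M'$ is nonzero.

Choose integers $k_i$ with $\sum k_ib_i=(n,0)$. Consider the operation
$$
Z_\lambda(t_1,t_2)\mapsto Z_\lambda(t_1+1,t_2)\prod_iQ_i^{k_i}
$$
on the vectors $Z_\lambda=\sq^{-p|_\lambda}\Gamma_\lambda I_\lambda$. By the definition of
regularity, it maps $M$ onto itself. It sends $I(f)$ to $I(f\det X\prod Q_i^{k_i})$, so it also
maps $M'$ onto itself. Hence $\mathfrak a$ is invariant under integer translations of $t_1$,
and likewise of $t_2$.

Order monomials first by the order of $Q^\beta$ and then by the power of $q$. The leading
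coefficients of the elements of $\mathfrak a$ form a nonzero ideal of $\C[t]$ which is
invariant under translation. Taking differences, we see that it contains 1. A series with
leading coefficient 1 is a unit, so $M'=M$. By Lemma \ref{gamma}, this is (i). The proof of
Theorem \ref{T2} is finished. \qed

\section{Consequences}

\subsection{Proof of Corollary \ref{C1}}

Let $S$ be toric, and let $\tau'$ be a formal variable in $H^*_T(V)$. By Theorem \ref{T2}(i),
the big $J$-function $J=L(\tau')1$ lies in the span of the $I(f)$ over
$\C[t,z^{\pm1}]\{Q\}[[\tau']]$. It is the only element of the span such that
\begin{enumerate}
\item[(a)] $J\equiv I(1)$ at $\tau'=0$,
\item[(b)] $z\log\big(J_\lambda/I_\lambda(1)\big)$ has no pole at $z=0$,
\item[(c)] $J=1+\tau'/z+O(z^{-2})$ at $z=\infty$.
\end{enumerate}
Indeed, as in Section \ref{s_mm}, the lowest term of the difference of two such elements is
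$L_0\varepsilon$ with $z\varepsilon$ polynomial in $z$. Since $L_0=1+O(z^{-1})$, condition (c)
forces $\varepsilon=0$.

The big $J$-function determines all equivariant genus 0 invariants, and $t=0$ gives the
ordinary ones. A rational surface other than $\PP^2$ is an iterated blow-up of a Hirzebruch
surface. Moving the centers to torus fixed points deforms it to a toric surface. The Hilbert
schemes deform with it, so the invariants are unchanged. \qed

\subsection{Del Pezzo surfaces}

We prove Corollary \ref{C2}. Choose the basis of $\Z^2$ for the anticanonical polygon, and
take the $h_i$ close to 1. Lemma \ref{lead} also holds for $h_i=1$, with the same expansion.
So every nonzero exponent $\beta$ in $I(1)$, $\tau$, and $v_1$ satisfies $c_1(S)\cdot\beta>0$.
By homogeneity, $v_1=1$, and $\tau$ is a scalar involving only classes with
$c_1(S)\cdot\beta=1$. There are no such classes on $\PP^2$ or $\PP^1\times\PP^1$. The string
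equation gives $L(\tau)1=e^{\tau/z}L1$. \qed

\vspace{8pt}
As an example, take $\Hilb_2(\PP^2)$, where
$$
W=Q_1(x_1+x_2)+Q_2(y_1+y_2)+\frac{Q_3}{\Delta}\Big(\frac1{x_1y_1}+\frac1{x_2y_2}\Big)\,.
$$
Let $\lambda$ consist of two distinct fixed points. At $t=0$, the series $I_\lambda(1)$ is the
constant term of $e^{W/z}$, expanded in $x_2/x_1$. The coefficient of $Q_1Q_2Q_3/z^3$ gives
$$
\sum_{d\,:\,\beta=\text{line}}q^{D\cdot d}\,\big\langle[\text{pt}]\,\psi\big\rangle_{0,1,d}
=q^{-1}+4+q\,.
$$
The first term is the contribution of the pencils of pairs on the line through two general points.

\subsection{Other surfaces}

The expectation of \cite{OP1} concerns all nonsingular surfaces. Our argument needs isolated
torus fixed points, and it reaches only the surfaces which deform to toric ones. The periods
\eqref{defZ} are formal in $Q$, and we make no claim about their convergence. As for $n=1$,
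the potential may have critical points other than the $\mathsf p_\lambda$ when $-K_S$ is not
nef. Theorem \ref{T2} presents the quantum differential equation as a quotient of the
completed Gauss-Manin system.

\end{document}
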